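\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\mm{{\mathfrak m}}
\def\Knl{K_0^{\mathrm{nl}}}
\def\tKnl{\widetilde K_0^{\mathrm{nl}}}
\def\Su{\operatorname{S}}
\def\SH{\operatorname{SH}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Sing{\operatorname{Sing}}
\def\Spec{\operatorname{Spec}}
\def\Aut{\operatorname{Aut}}
\def\adj{\operatorname{adj}}
\def\gr{\operatorname{gr}}
\let\epsilon=\varepsilon
\let\phi=\varphi

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

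\begin{document}

\title[Non-linear $K_0$]{Non-linear $K_0$: retracts of polynomial
rings that are not stably polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non-linear analogue of Serre's problem has a
negative answer even stably. There is a retract of a polynomial
ring over $\QQ$ that does not become a polynomial ring after
adjoining variables and extending the field. The Grothendieck group
of such retracts is $K_0$ of the non-linear theory on which
polyhedral $K$-theory was modelled. It has infinite rank over every
field of characteristic $0$, and the rank of the continuum over
$\CC$. The retracts come from an algebraic Oka principle for
suspensions of affine varieties. They are distinguished by a
Whitehead torsion defined through Hodge theory.
\end{abstract}

\maketitle

\section{Introduction}\label{INTR}

In \cite{BrG2,BrG3} Bruns and Gubeladze attached $K$-groups to a
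commutative ring and a lattice polytope, with the graded
automorphisms of polytopal algebras in place of invertible
matrices. In their dictionary the retracts of an algebra stand for
projective modules, and hence for $K_0$ \cite{BrG1}. As they
explain in \cite{BrG2}, polytopes serve as a compact substitute for
an older and harder subject, the non-linear $K$-theory of Bass,
Connell and Wright \cite{Con,BCW}, where polynomial rings replace
free modules. That theory belongs to an unbounded polyhedron, the
orthant $\RR^n_+$, for which doubling along a facet amounts to
adjoining a variable. The introduction of \cite{BrG3} asks how far
the polyhedral $K$-groups are from the usual ones. We take up this
question for the non-linear theory in degree $0$.

An algebra over a field $k$ is \emph{projective} if it is a retract
of a polynomial ring $k[x_1,\dots,x_N]$. Projective algebras form a
monoid under the tensor product, and we write $\Knl(k)$ for its
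Grothendieck group. The linear theory suggests $\Knl(k)=\ZZ$. The
corresponding form of Serre's problem is Costa's question
\cite{Cos}: is every projective algebra a polynomial ring?

The answer is yes for $N\le2$ \cite{Cos}, and for $N=3$ in
characteristic $0$ \cite{N}. In general it is no, because Zariski
cancellation fails. This was shown by Gupta \cite{Gu} in positive
characteristic and recently over $\CC$ in \cite{O}; see also
\cite{X}. However, a counterexample to cancellation is \emph{stably
polynomial}: it becomes a polynomial ring when variables are
adjoined. Such algebras are the analogues of stably free modules,
and $K$-theory does not see them. To our knowledge, no projective
algebra over a field was known that is not stably polynomial.

We prove the following.

(a) \emph{There is a projective $\QQ$-algebra that is not stably
polynomial over any field of characteristic $0$.} More precisely,
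$\Knl(k)$ has infinite rank for every such field $k$, and
$\Knl(\CC)$ has the rank of the continuum (Theorem \ref{main}). In
particular, there are smooth affine $\AA^1$-contractible complex
varieties $Y$ such that no product $Y\times\AA^m$ is an affine
space. (See \cite{AO} for a survey of contractible varieties.)

(b) An algebraic Oka principle. Let $g=(g_1,\dots,g_r)$ define a
smooth complete intersection, let $c\ge r+2$, and let $Y$ be the
variety
$$
g(x)=z_1y_1+\dots+z_cy_c,\qquad z_i\in\AA^1,\ y_i\in\AA^r.
$$
Then every motivic homotopy class of maps from a smooth affine
variety to $Y$ contains a morphism, and homotopic morphisms differ
by a polynomial family of automorphisms of $Y$ (Theorem \ref{oka}).
Consequently $Y$ is a retract of an affine space as soon as it is
$\AA^1$-contractible.

(c) A torsion invariant of acyclic complex varieties. It is
multiplicative on products and trivial on affine spaces (Section
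\ref{TORSION}).

(d) A realization theorem. If a group $G$ acts on a smooth complete
intersection $Z$, then every unit of $\ZZ[G]$, acting on the
homology of $Z$, gives the torsion of a retract of an affine space
(Theorem \ref{realize}). For (a) we use the unit
$\alpha+\alpha^{-1}-1$, where $\alpha$ has order $5$.

The proof of (b) follows the pattern of the Quillen--Suslin--Lindel
theory \cite{Qu,Su,Li}, in the form given to it in \cite{CO}, and
uses the criterion of Asok, Hoyois and Wendt \cite{AHW1,AHW2}, who
treat homogeneous spaces. Our varieties need not be homogeneous
under an algebraic group. We use instead all families of
automorphisms parametrized by affine spaces, an algebraic version
of Gromov's sprays \cite{Gr}. Suspensions and affine modifications
as sources of contractible varieties are due to Kaliman and
Zaidenberg \cite{KZ}; for their motivic homotopy types see
\cite{ADO,DPO}. The construction in (c) adapts Bittner's use of weak
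factorization \cite{Bi} to determinant lines, and is modelled on
the Poincar\'e--Reidemeister metric in topology \cite{FT}.

Sections \ref{SUSP}--\ref{OKA} produce the retracts. Section
\ref{TORSION} is independent of Sections \ref{ELEM} and \ref{OKA},
and the two parts are combined in Section \ref{REAL}.

Two questions are left open:
\begin{enumerate}
\item Is every \emph{direct factor} of an affine space stably an
affine space?
\item Does (a) hold in positive characteristic?
\end{enumerate}
For the first, our method yields retractions but no product
decompositions. For the second, the obstacle is our use of weak
factorization and Hodge theory. We also obtain no explicit bound on
the dimension of the examples.

Throughout, $k$ is a field of characteristic $0$ and all algebras
are commutative.

\section{Projective algebras and suspensions}\label{SUSP}

\subsection{The reduced Grothendieck group}

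The spectrum of a projective algebra is a retract of an affine
space. It is smooth, and over $\CC$ it is topologically
contractible. We put
$$
\tKnl(k)=\Knl(k)/\ZZ\cdot[k[x]].
$$
A stably polynomial algebra has class $0$ in this group.

\subsection{Facts from motivic homotopy theory}\label{MOTIV}

We write $[W,Y]$ for the set of maps in the unpointed
$\AA^1$-homotopy category over $k$, $\SH(k)$ for the stable
category, and $T=\AA^1/(\AA^1\setminus0)$. An \emph{affine bundle}
is a Zariski locally trivial bundle whose fiber is an affine space.
It is a weak equivalence. A smooth variety $X$ is \emph{stably
contractible} if $\Sigma^\infty X_+\to\Sigma^\infty(\Spec k)_+$ is
an isomorphism.

For a $k$-algebra $A$ let $\Sing Y(A)$ be the simplicial set
$Y(A[\Delta^\bullet])$, where
$A[\Delta^n]=A[s_0,\dots,s_n]/(\sum s_i-1)$. A \emph{Nisnevich
square} consists of the rings $A$, $A_t$, $A'$, $A'_t$, where $A$
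is smooth, $A\to A'$ is \'etale, $t\in A$, and $A/tA\cong A'/tA'$.
We use three known results.

\begin{itemize}
\item[(M1)] \emph{Purity} \cite{MV}. Let $X$ be smooth, and suppose
that the zero scheme $Z$ of $r$ functions on $X$ is smooth of
codimension $r$. Then $X/(X\setminus Z)\simeq T^r\wedge Z_+$. This
is natural for morphisms $X'\to X$ under which the pulled back
functions satisfy the same hypothesis.

\item[(M2)] \emph{Stabilization} \cite{V}. For a pointed smooth
variety $X$, the set of endomorphisms of $\Sigma^\infty X$ is the
colimit over $c$ of the sets of pointed homotopy classes
$T^c\wedge X\to T^c\wedge X$. Moreover, algebraic $K$-theory is
representable in $\SH(k)$.

\item[(M3)] \emph{Affine representability} \cite{AHW1},
\cite[\S2.1]{AHW2}. Suppose that $\Sing Y$ takes all Nisnevich
squares to homotopy cartesian squares. Then
$\pi_0\Sing Y(A)\to[\Spec A,Y]$ is bijective for all smooth
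$k$-algebras $A$.
\end{itemize}

\subsection{Suspensions}

A \emph{smooth complete intersection} is a variety $X\subset\AA^n$
given together with equations $g=(g_1,\dots,g_r)$, $r\ge1$, whose
Jacobian matrix has rank $r$ at all points of $X$.

\begin{definition}
The \emph{$c$-fold suspension} of $X$ is the variety
$$
\Su^cX=\bigl\{(x,y,z)\in\AA^n\times(\AA^r)^c\times\AA^c\ :\
g(x)=z_1y_1+\dots+z_cy_c\bigr\}.
$$
\end{definition}

\begin{lemma}\label{susp}
Let $Y=\Su^cX$.
\begin{itemize}
\item[(a)] The projection $z:Y\to\AA^c$ is smooth. It is an affine
bundle over $\AA^c\setminus0$, and its fiber over $0$ is
$X\times\AA^{rc}$.
\item[(b)] If $X$ is pointed by $x_0\in X(k)$, then
$Y\simeq T^c\wedge X$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Where $z_j\ne0$ the equations can be solved for $y_j$. Where
$z=0$ we have $x\in X$, and the derivative with respect to $x$ has
rank $r$.

(b) Let $Y^\circ=\{z\ne0\}$. The section $z\mapsto(x_0,0,z)$
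restricts to a weak equivalence $\AA^c\setminus0\to Y^\circ$. Hence
$Y\simeq Y/\AA^c$ is the cofiber of
$\AA^c/(\AA^c\setminus0)\to Y/Y^\circ$. By (M1) this is the map
$T^c\wedge\{x_0\}_+\to T^c\wedge(X\times\AA^{rc})_+$, whose cofiber
is $T^c\wedge X$.
\end{proof}

\begin{lemma}\label{ci}
A stably contractible smooth affine variety $X$ is isomorphic to a
smooth complete intersection.
\end{lemma}

\begin{proof}
By (M2) we have $K_0(X)=\ZZ$. So the conormal module $I/I^2$ of a
closed embedding $X\subset\AA^n$ is stably free, and after
increasing $n$ it is free. Lift a basis to $f_1,\dots,f_r\in I$. By
Nakayama's lemma there is $e\equiv1\bmod I$ such that the $f_i$
generate $I_e$. Now $X$ is defined in $\AA^{n+1}$ by
$f_1,\dots,f_r$ and $ex_{n+1}-1$.
\end{proof}

\section{Families of automorphisms}\label{ELEM}

In this section and the next, $X$ is a smooth complete intersection
with $r$ equations, $c\ge r+2$, and $Y=\Su^cX$. Let $o\in Y(k)$ be
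the point with $x=0$, $z=(0,\dots,0,1)$ and
$y=(0,\dots,0,g(0))$.

\subsection{The group $\GG(A)$}

\begin{definition}
A \emph{family} is an automorphism $\phi$ of $\AA^m\times Y$ over
$\AA^m$, for some $m$, whose fiber over the origin is the identity.
For a $k$-algebra $A$ and $a\in A^m$ let $\phi_a$ be the induced
automorphism of $Y_A$. The set of all $\phi_a$, for all $\phi$ and
$a$, is denoted by $\GG(A)$.
\end{definition}

Families over $\AA^m$ and $\AA^{m'}$ can be composed to a family
over $\AA^{m+m'}$. Thus $\GG(A)$ is a group. It is functorial in
$A$, commutes with finite products of rings, and acts on $Y(A)$. We
write $f\sim f'$ if $f,f'\in Y(A)$ lie in the same orbit. An
equivalence over a localization of $A$ involves only finitely many
denominators.

\begin{lemma}\label{denom}
For every family $\phi$ there is an integer $N$ with the following
property. If $t\in A$, $a\in t^{-j}A^m\subset A_t^m$ and
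$b\in A^m$, then $\phi_{a+t^{jN}b}\,\phi_a^{-1}$ lies in the image
of $\GG(A)\to\GG(A_t)$.
\end{lemma}

\begin{proof}
First treat $a$, $b$, $t$ as indeterminates. The coordinate
functions of $\phi_{a+b}\phi_a^{-1}$ and of its inverse lie in
$k[Y][a,b]$, and for $b=0$ they are those of the identity. Let $N$
bound their degrees in $a$. After the substitution $a\mapsto a/t$,
$b\mapsto t^Nb$ they lie in $k[Y][a,t,b]$. Therefore
$\phi_{a/t+t^Nb}\,\phi_{a/t}^{-1}$ extends to a family over
$\AA^{2m+1}$. Specialize this family, with $t^j$ in place of $t$.
\end{proof}

\subsection{Patching}

\begin{lemma}\label{factor}
Let $A\to A'$ be a homomorphism and $t\in A$, and suppose that
$A/tA\to A'/tA'$ is surjective. Then every element of $\GG(A'_t)$
is the image of a product $\epsilon'\epsilon$ with
$\epsilon'\in\GG(A')$ and $\epsilon\in\GG(A_t)$.
\end{lemma}

\begin{proof}
Consider $\phi_{a'}$ with $a'\in t^{-j}(A')^m$. Since $A'=A+t^MA'$
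for all $M$, we can write $a'=a+t^{jN}b$ with $a\in t^{-j}A^m$ and
$b\in(A')^m$. Then
$\phi_{a'}=(\phi_{a+t^{jN}b}\,\phi_a^{-1})\,\phi_a$, and Lemma
\ref{denom} applies to the first factor.
\end{proof}

\begin{lemma}\label{quillen}
Let $A$ be a domain and $f\in Y(A[s])$. If $f\sim f(0)$ over
$A_\mm[s]$ for all maximal ideals $\mm$, then $f\sim f(0)$ over
$A[s]$.
\end{lemma}

\begin{proof}
Let $J$ be the set of all $t\in A$ for which $f(s+ts')\sim f(s)$
over $A[s,s']$. Substitutions in $s$ and $s'$ show that $J$ is an
ideal.

Given $\mm$, choose $t\notin\mm$ such that $f=\phi_{a(s)}f(0)$ over
$A_t[s]$, say with $a(s)\in t^{-j}A[s]^m$. Then
$$
f(s+t^Ms')=\phi_{a(s+t^Ms')}\,\phi_{a(s)}^{-1}\,f(s),
$$
and $a(s+t^Ms')-a(s)\in t^{M-j}A[s,s']^m$. For $M\ge j+jN$ the
automorphism on the right comes from $\GG(A[s,s'])$ by Lemma
\ref{denom}. As $A$ is a domain, the equation holds over $A[s,s']$,
and $t^M\in J$. Hence $1\in J$. It remains to set $s=0$.
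\end{proof}

\subsection{Elementary automorphisms and transitivity}

Let $I=\{2,\dots,r+1\}$, let $y_I$ be the square matrix with
columns $y_i$, $i\in I$, and put $\delta=\det y_I$. The following
formulas define families, with parameters $\lambda\in\AA^1$,
$a\in\AA^n$, $b\in\AA^r$ and indices $i\ne j$:
\begin{alignat}{2}
z_i&\mapsto z_i+\lambda z_j,&\qquad
y_j&\mapsto y_j-\lambda y_i;\tag{E1}\\
y_i&\mapsto y_i+z_jb,&\qquad
y_j&\mapsto y_j-z_ib;\tag{E2}\\
x&\mapsto x+z_ja,&\qquad
y_j&\mapsto y_j+\frac{g(x+z_ja)-g(x)}{z_j};\tag{E3}\\
x&\mapsto x+\delta a,&\qquad
z_I&\mapsto z_I+\adj(y_I)\,\frac{g(x+\delta a)-g(x)}{\delta}.
\tag{E4}
\end{alignat}
Coordinates that are not listed remain fixed. The quotients are
polynomials, the equations of $Y$ are preserved, and changing the
sign of the parameter gives the inverse.

\begin{lemma}\label{semiloc}
Let $f=(x,y,z)\in Y(A)$. If $A/z_1A$ has only finitely many maximal
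ideals, then $f\sim o$. In particular this holds if $A$ is local,
or if $A=R[s]$ with $R$ local and $z_1$ monic.
\end{lemma}

\begin{proof}
We claim that over a field $K\supset k$ any point can be moved to
one with $z_2\ne0$ by a family that preserves $z_1$. If $z\ne0$,
use (E1) with $i=2$, if necessary. If $z=0$, then $x\in X(K)$. At
such a point (E3) fixes $x$ and adds to $y_j$ the image of $a$
under the Jacobian matrix of $g$, which is an arbitrary vector of
$K^r$. So we may assume that $y_I$ is the unit matrix. Now (E4)
replaces $z_2$ by $g_1(x+a)$, and this is non-zero for a suitable
$a\in K^n$.

Let $\mm_1,\dots,\mm_l$ be the maximal ideals containing $z_1$.
Apply the claim over each field $A/\mm_i$, lift the parameters to
elements of $A$ that vanish modulo $\mm_j$ for $j\ne i$, and
compose the $l$ automorphisms. Afterwards $z_1A+z_2A=A$.

Since $c\ge3$, we can reach $z_c=1$ by (E1), and then
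$z=(0,\dots,0,1)$. Next we reach $x=0$ by (E3), and $y_i=0$ for
$i<c$ by (E2), both with $j=c$. The resulting point is $o$.
\end{proof}

\begin{proposition}\label{polyn}
Let $K\supset k$ be a field. Every $f\in Y(K[s_1,\dots,s_d])$ is
equivalent to $o$.
\end{proposition}

\begin{proof}
For $d=0$ this is Lemma \ref{semiloc}. Let $d>0$. An element of
$\GG(K)$ moves the value of $f$ at the origin to a point with
$z_1=1$, so we may assume $z_1\ne0$. After a linear change of
variables, $z_1$ is a scalar multiple of a monic polynomial in
$s_d$ over $A=K[s_1,\dots,s_{d-1}]$. By Lemma \ref{semiloc} both
$f$ and $f|_{s_d=0}$ are equivalent to $o$ over each
$A_\mm[s_d]$. Lemma \ref{quillen} gives $f\sim f|_{s_d=0}$, and we
conclude by induction.
\end{proof}

We need the following form of the presentation lemma of Ojanguren
and Gabber; see \cite[\S1]{CO} and \cite[Theorem 3.1.1]{CHK}.
\emph{Let $R$ be the local ring of a smooth $k$-variety at a closed
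point, and let $t\in R$ be a non-zero non-unit. Then there are a
local ring $R_0$ of an affine space over $k$, an essentially
\'etale local homomorphism $R_0\to R$, and $t_0\in R_0$, such that
$R_{t_0}=R_t$ and $R_0/t_0R_0\cong R/t_0R$.}

\begin{theorem}\label{invar}
If $A$ is a smooth $k$-algebra and $f\in Y(A[s])$, then
$f\sim f(0)$.
\end{theorem}

\begin{proof}
We may assume that $A$ is a domain. By Lemma \ref{quillen} it is
enough to prove $f\sim o$ over $R[s]$ for $R=A_\mm$.

Proposition \ref{polyn}, applied to the field of fractions of $R$,
gives $f\sim o$ over $R_t[s]$ for some $t\ne0$. We may assume that
$t$ is not a unit. Choose $R_0$ and $t_0$ as above. By Lemma
\ref{factor} we have $f=\epsilon'\epsilon\,o$ over $R_t[s]$, with
$\epsilon'\in\GG(R[s])$ and $\epsilon\in\GG((R_0)_{t_0}[s])$. The
coordinates of $(\epsilon')^{-1}f=\epsilon\,o$ lie in
$R[s]\cap(R_0)_{t_0}[s]$, which is $R_0[s]$ by faithful flatness.

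Thus we may assume that $R$ is a localization of a polynomial ring
$A_0$ over $k$. By Lemma \ref{semiloc} we may also assume
$f(0)=o$. Then there is $e\in A_0$, invertible in $R$, such that
$f(es)$ has its coordinates in $A_0[s]$. Proposition \ref{polyn}
gives $f(es)\sim o$. Now substitute $s/e$ for $s$.
\end{proof}

\section{An algebraic Oka principle}\label{OKA}

\begin{theorem}\label{oka}
For every smooth $k$-algebra $A$ the natural map
$$
Y(A)/\GG(A)\to[\Spec A,Y]
$$
is well defined and bijective.
\end{theorem}

\begin{proof}
The points $f$ and $\phi_af$ are joined by the path $\phi_{sa}f$.
Conversely, the ends of a path are equivalent by Theorem
\ref{invar}. Hence $\pi_0\Sing Y(A)=Y(A)/\GG(A)$, and it remains to
verify the hypothesis of (M3).

For a $k$-algebra $A$ put
$$
\cP(A)=\{\epsilon\in\GG(A[s]):\epsilon(0)=1\}.
$$
This group acts on $Y(A)$ through the surjection
$\epsilon\mapsto\epsilon(1)$ onto $\GG(A)$. The natural homotopy
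$\epsilon(s)\mapsto\epsilon(\lambda s)$ shows that the simplicial
group $\cP(A[\Delta^\bullet])$ is contractible.

Consider a Nisnevich square. Let $Y_0$, $Y_1$, $Y_2$, $Y_{12}$ be
the values of $\Sing Y$ on $A$, $A_t$, $A'$, $A'_t$. Let $P_1$,
$P_2$, $P_{12}$ be the simplicial groups
$\cP(-[\Delta^\bullet])$ of the last three rings, and put
$P_0=P_1\times_{P_{12}}P_2$. The same homotopy contracts $P_0$.
Since $Y$ is a Nisnevich sheaf, $Y_0=Y_1\times_{Y_{12}}Y_2$.
Moreover,
\begin{equation}\label{double}
P_{12}=P_2\,P_1\quad\text{in each simplicial degree.}
\end{equation}
Indeed, Lemma \ref{factor} writes an element of $P_{12}$ as
$\epsilon'\epsilon$ with $\epsilon'(0)\epsilon(0)=1$, and we
replace the factors by $\epsilon'\epsilon'(0)^{-1}$ and
$\epsilon(0)^{-1}\epsilon$.

By repeated use of Theorem \ref{invar}, each component of $Y_{12}$
is the $P_{12}$-orbit of one of its vertices. In particular
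$Y_{12}$ is a Kan complex. The map
\begin{equation}\label{pathobj}
P_{12}\times Y_{12}\to Y_{12}\times Y_{12},\qquad
(\epsilon,f)\mapsto(f,\epsilon f),
\end{equation}
is equivariant for $\Gamma=P_{12}\times P_{12}$, which acts on the
source by
$(\eta,\eta')(\epsilon,f)=(\eta'\epsilon\eta^{-1},\eta f)$. On each
component of the source it has the form
$\Gamma/\Gamma_1\to\Gamma/\Gamma_2$ for simplicial subgroups
$\Gamma_1\subset\Gamma_2$. So it is a Kan fibration. As $P_{12}$ is
contractible, \eqref{pathobj} is a path object for $Y_{12}$.
Consequently the homotopy pullback of $Y_1\to Y_{12}\leftarrow Y_2$
is
$$
M=\{(f_1,f_2,\epsilon)\in Y_1\times Y_2\times P_{12}\ :\
\epsilon f_1=f_2\text{ in }Y_{12}\}.
$$

Now consider
$$
\Theta:Y_0\times P_1\times P_2\to M,\qquad
(f,\epsilon_1,\epsilon_2)\mapsto
(\epsilon_1f,\epsilon_2f,\epsilon_2\epsilon_1^{-1}).
$$
This map is surjective by \eqref{double} and the sheaf property.
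Its fibers are the orbits of the free action of $P_0$ given by
$$
(\eta_1,\eta_2)(f,\epsilon_1,\epsilon_2)=
\bigl((\eta_1,\eta_2)f,\ \epsilon_1\eta_1^{-1},\
\epsilon_2\eta_2^{-1}\bigr).
$$
Thus $\Theta$ is a principal fibration with contractible fiber, and
so a weak equivalence. Since $P_1$ and $P_2$ are contractible, the
canonical map $Y_0\to M$, $f\mapsto\Theta(f,1,1)$, is a weak
equivalence as well.
\end{proof}

\begin{corollary}\label{retract}\leavevmode\par
\begin{itemize}
\item[(a)] $Y$ is a retract of an affine space if and only if it is
$\AA^1$-contractible.
\item[(b)] If $X$ is stably contractible and $X(k)\ne\emptyset$,
then $\Su^cX$ is a retract of an affine space for all large $c$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) A retract of an affine space is $\AA^1$-contractible.
Conversely, apply Theorem \ref{oka} to $A=k[Y]$. The identity of
$Y$ has the form $\phi_a\,o$ for a family $\phi$ and a morphism
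$a:Y\to\AA^m$. Then $b\mapsto\phi_b(o)$ is a morphism
$\AA^m\to Y$ that is left inverse to $a$.

(b) By (M2) the identity of $T^c\wedge X$ is null-homotopic for
large $c$, as was observed in \cite{HKO}. Now use Lemma
\ref{susp}(b) and part (a).
\end{proof}

\section{Torsion of acyclic varieties}\label{TORSION}

In this section a variety is a reduced separated scheme of finite
type over $\CC$. Cohomology has rational coefficients and carries
its mixed Hodge structure.

\subsection{Hodge operators}\label{HODGE}

Let $H$ be a rational mixed Hodge structure. For $w\in\CC^*$ let
$h_w$ be the automorphism of $\gr^WH\otimes_\QQ\CC$ that acts on
the $(p,q)$-component by $w^{p-q}$. A field automorphism $\rho$ of
$\CC$ acts on the same space through the second factor.

\begin{definition}
A \emph{Hodge operator} is a finite product of operators
$\rho h_w\rho^{-1}$.
\end{definition}

A Hodge operator $h$ is $\CC$-linear and is defined for all $H$ at
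once. It commutes with morphisms of mixed Hodge structures, is
compatible with tensor products, and is trivial on $\QQ(j)$. We fix
$h$, and for $\lambda\in\CC^*$ we let $H_\lambda$ denote its
generalized $\lambda$-eigenspace. The functor $H\mapsto H_\lambda$
is exact and ignores Tate twists. So we omit these twists.

\subsection{Norms on determinant lines}

For a variety $X$ put
$$
\cL_\lambda(X)=\bigotimes_i
\bigl(\det H^i_c(X)_\lambda\bigr)^{(-1)^i},\qquad
\cN_\lambda(X)=\cL_\lambda(X)\otimes\cL_{1/\lambda}(X),
$$
and $\chi_\lambda(X)=\sum(-1)^i\dim H^i_c(X)_\lambda$. Only norms
on these lines will matter, so isomorphisms between them are taken
up to sign.

For a closed subvariety $Z\subset X$ the long exact sequence gives
the \emph{excision isomorphism}
$$
\cN_\lambda(X)\cong\cN_\lambda(Z)\otimes\cN_\lambda(X\setminus Z).
$$
These isomorphisms are associative for chains
$Z'\subset Z\subset X$. In fact, such a chain gives an octahedron
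in the derived category of mixed Hodge structures \cite{Sa}, and
the determinant of cohomology respects octahedra \cite{Br}. Thus a
finite stratification identifies $\cN_\lambda(X)$ with the tensor
product of the lines of the strata, compatibly with refinement.

If $X$ is smooth, projective and of pure dimension $d$, then
Poincar\'e duality pairs $H^i(X)_\lambda$ perfectly with
$H^{2d-i}(X)_{1/\lambda}$. The \emph{Poincar\'e norm} on
$\cN_\lambda(X)$ is the one for which dual bases give an element of
norm $1$. We also see that $\chi_\lambda=\chi_{1/\lambda}$, first
for such $X$ and then, by additivity, for all varieties.

\begin{lemma}\label{blowup}
Let $V$ be smooth and projective, and let $p:\widetilde V\to V$ be
the blow-up of a smooth center $Z$, with exceptional divisor $E$.
Then the isomorphism
$$
\cN_\lambda(\widetilde V)\otimes\cN_\lambda(E)^{-1}\cong
\cN_\lambda(V\setminus Z)\cong
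\cN_\lambda(V)\otimes\cN_\lambda(Z)^{-1}
$$
is an isometry for the Poincar\'e norms.
\end{lemma}

\begin{proof}
We may assume that $V$ and $Z$ are connected. Let $e$ be the
codimension of $Z$, $j:E\to\widetilde V$ the inclusion, and
$\xi=j^*[E]$. Then
$$
H^*(E)=\bigoplus_{i=0}^{e-1}\xi^iH^*(Z),\qquad
H^*(\widetilde V)=p^*H^*(V)\oplus
\bigoplus_{i=0}^{e-2}j_*\bigl(\xi^iH^*(Z)\bigr).
$$
The integral $\int_E\xi^iab$, with $a,b\in H^*(Z)$, vanishes for
$i<e-1$ and equals $\pm\int_Zab$ for $i=e-1$. So the pairing on $E$
is block triangular, with $\pm$ the pairing of $Z$ on the
antidiagonal. The same holds for the second summand of
$H^*(\widetilde V)$. This summand is orthogonal to $p^*H^*(V)$, and
$p^*$ preserves the pairings. Hence the two decompositions give
isometries
$$
\cN_\lambda(E)\cong\cN_\lambda(Z)^{\otimes e},\qquad
\cN_\lambda(\widetilde V)\cong
\cN_\lambda(V)\otimes\cN_\lambda(Z)^{\otimes(e-1)}.
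$$
The long exact sequence of $(V,Z)$ injects into that of
$(\widetilde V,E)$. Therefore the isomorphism in the lemma is
induced by the restriction map
$H^*(\widetilde V)/H^*(V)\to H^*(E)/H^*(Z)$. This map sends
$j_*(\xi^ia)$ to $\xi^{i+1}a$, so it matches the $e-1$ copies of
$H^*(Z)$ on the two sides.
\end{proof}

\begin{theorem}\label{norm}
There is a unique choice of norms on the lines $\cN_\lambda(X)$,
for all varieties $X$, such that
\begin{itemize}
\item[(i)] isomorphisms of varieties and excision isomorphisms are
isometries;
\item[(ii)] smooth projective varieties carry the Poincar\'e norm.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that the norms are defined, with (i) and (ii), in
dimensions $<d$, and let $\dim X=d$. Choose a smooth
quasi-projective open set $U\subset X$ of pure dimension $d$ with
$\dim(X\setminus U)<d$, and a smooth projective compactification
$\overline U$. We are forced to define the norm through
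$$
\cN_\lambda(X)\cong\cN_\lambda(X\setminus U)\otimes
\cN_\lambda(\overline U)\otimes
\cN_\lambda(\overline U\setminus U)^{-1}.
$$
By associativity and induction, it does not change if we shrink $U$
and keep $\overline U$. So it is enough to compare two
compactifications of the same $U$.

By the weak factorization theorem \cite{AKMW}, they are joined by
blow-ups and blow-downs of smooth projective varieties along smooth
centers disjoint from $U$. Consider one step $\widetilde V\to V$,
in the notation of Lemma \ref{blowup}. By induction the two norms
on $\cN_\lambda(U)$ are obtained from the two norms on
$\cN_\lambda(V\setminus Z)$ in that lemma by dividing by the line
of $V\setminus(Z\cup U)$, a variety of dimension $<d$. Hence they
agree.

Since the norm is independent of the choices, it is invariant under
isomorphisms and satisfies (ii). For a closed subvariety
$Z\subset X$, choose $U$ as a disjoint union of open sets
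$U_1\subset Z$ and $U_2\subset X\setminus Z$, and compactify them
separately. Then excision is an isometry by associativity and
induction.
\end{proof}

\begin{proposition}\label{kunneth}\leavevmode\par
\begin{itemize}
\item[(a)] The K\"unneth isomorphism
$$
\cN_\lambda(X\times X')\cong\bigotimes_{\mu\nu=\lambda}
\cN_\mu(X)^{\otimes\chi_\nu(X')}\otimes
\cN_\nu(X')^{\otimes\chi_\mu(X)}
$$
is an isometry.
\item[(b)] If $E\to X$ is an affine bundle, then integration along
the fibers induces an isometry
$\cN_\lambda(E)\cong\cN_\lambda(X)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The ratio of the two norms is multiplicative under excision in
$X$ and in $X'$. It equals $1$ if both are smooth and projective,
since tensor products of dual bases are dual up to signs. Such
varieties generate the Grothendieck group of varieties.

(b) By stratifying $X$ we reduce to trivial bundles, and then to
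$X\times\AA^1$. Now (a) applies, because
$\AA^1=\PP^1\setminus\{\infty\}$ shows that the square of the
fundamental class has norm $1$ in $\cN_1(\AA^1)$.
\end{proof}

\subsection{The torsion}

From now on $\lambda\ne1$.

\begin{definition}
Suppose that $H^*_c(X)_\lambda=H^*_c(X)_{1/\lambda}=0$. Then
$\cN_\lambda(X)=\CC$ canonically, and the \emph{torsion} of $X$ is
$$
\tau_\lambda(X)=\|1\|\in\RR_{>0}.
$$
\end{definition}

The torsion is defined for every smooth variety $X$ with the
rational homology of a point, since then $H_c^*(X)$ is a single
Tate structure. We call such a variety \emph{acyclic}.

\begin{corollary}\label{tors}
Let $X$ and $X'$ be acyclic.
\begin{itemize}
\item[(a)] $\tau_\lambda(\AA^n)=1$ and
$\tau_\lambda(X\times X')=\tau_\lambda(X)\,\tau_\lambda(X')$. In
particular, $\log\tau_\lambda$ defines a homomorphism
$\tKnl(\CC)\to\RR$.
\item[(b)] If $X$ is a smooth complete intersection, then
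$\tau_\lambda(\Su^cX)=\tau_\lambda(X)$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) follows from Proposition \ref{kunneth}, because $\chi_\mu(X)$
and $\chi_\mu(X')$ equal $1$ for $\mu=1$ and vanish otherwise.

(b) By Lemma \ref{susp}(a), $\Su^cX$ is the union of
$X\times\AA^{rc}$ and an affine bundle over $\AA^c\setminus0$. The
latter has torsion $1$, by (a), excision and Proposition
\ref{kunneth}(b).
\end{proof}

\section{Retracts with prescribed torsion}\label{REAL}

If $k\subset\CC$, then homology and torsion of a $k$-variety refer
to its complexification. For an automorphism $u$ of the graded
mixed Hodge structure $H_*(Z)$ put
$$
\Delta_\lambda(u)=\prod_i\,\bigl|\det\bigl(u\,|\,H_i(Z)_\lambda\bigr)
\det\bigl(u\,|\,H_i(Z)_{1/\lambda}\bigr)\bigr|^{(-1)^i}.
$$

\subsection{Mapping cones}

\begin{proposition}\label{cone}
Let $k\subset\CC$, let $D\subset\AA^N$ be a smooth hypersurface,
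and let $\gamma:D\to D$ be a morphism such that
$\Sigma^\infty\gamma_+$ is an isomorphism. Then there is a stably
contractible smooth affine variety $X_\gamma$ with a $k$-point such
that
$$
\tau_\lambda(X_\gamma)=\Delta_\lambda(\gamma_*)^{-1}
$$
for all $h$ and all $\lambda\ne1$.
\end{proposition}

\begin{proof}
Let $B=\AA^N\times\AA^N$, and let $t$ be the equation of $D$ on the
first factor. Its zero set is $D'=D\times\AA^N$. It contains the
graph $\Gamma=\{(\gamma(w),w):w\in D\}$, whose ideal we denote by
$J$. Put
$$
X_\gamma=\Spec k[B][J/t],
$$
and let $\pi:X_\gamma\to B$ be the natural map. Locally along
$\Gamma$ the ideal $J$ is generated by $t$ and further local
parameters $w_1,\dots,w_N$, and $X_\gamma$ is obtained by adjoining
the $w_i/t$. Hence $X_\gamma$ is smooth, and the zero scheme $E$ of
$t$ on $X_\gamma$ is an affine bundle over $\Gamma\cong D$.
Moreover, $\pi$ identifies $X_\gamma\setminus E$ with
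$U=B\setminus D'$, which has $k$-points.

The map $\pi:E\to D'$ covers $\gamma$ with respect to the affine
bundles $E\to D$ and $D'\to D$. By (M1) the map
$X_\gamma/U\to B/U$ is therefore equivalent to $T\wedge\gamma_+$.
It follows that $\Sigma^\infty\pi_+$ is an isomorphism. So
$X_\gamma$ is stably contractible, and in particular acyclic.

Poincar\'e duality identifies the excision sequences of
$E\subset X_\gamma$ and $D'\subset B$ with the Gysin sequences in
homology, without changing the parity of degrees. Since
$\pi^*D'=E$, the map $\pi_*$ is a morphism from the first sequence
to the second, and it is the identity on the terms for $U$. By
Proposition \ref{kunneth}(b), the induced map
$\pi_*:\cN_\lambda(E)\to\cN_\lambda(D')$ multiplies norms by
$\Delta_\lambda(\gamma_*)$.

Write $1\in\cN_\lambda(X_\gamma)$ as $e\otimes a$, with
$e\in\cN_\lambda(E)$ and $a\in\cN_\lambda(U)$. Then
$1\in\cN_\lambda(B)$ corresponds to $\pi_*e\otimes a$. Hence
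$$
1=\tau_\lambda(B)=\Delta_\lambda(\gamma_*)\,\|e\|\,\|a\|
=\Delta_\lambda(\gamma_*)\,\tau_\lambda(X_\gamma).\qedhere
$$
\end{proof}

\subsection{Realization of units}

\begin{theorem}\label{realize}
Let $k\subset\CC$, let a group $G$ act on a smooth complete
intersection $Z$ over $k$, and let $u$ be a unit of $\ZZ[G]$. Then
there is a retract $Y$ of an affine space over $k$ such that
$$
\tau_\lambda(Y)=\Delta_\lambda\bigl(u\,|\,H_*(Z)\bigr)
$$
for all $h$ and all $\lambda\ne1$.
\end{theorem}

\begin{proof}
Let $Z\subset\AA^n$ have equations $f_1,\dots,f_r$. The smooth
hypersurface
$$
Q=\{(x,v)\in\AA^n\times\AA^r:\ v_1f_1(x)+\dots+v_rf_r(x)=1\}
$$
is an affine bundle over $\AA^n\setminus Z$. Choose a base point in
$Q(k)$. By (M1) we have $S^1\wedge Q\simeq T^r\wedge Z_+$. As
$\SH(k)$ is additive, $u$ defines an automorphism of
$\Sigma^\infty Z_+$, and hence one of $\Sigma^\infty Q$. By (M2) it
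is represented by a self-map of $T^c\wedge Q$ for some $c\ge3$.

Let $D=\Su^cQ$. This is a smooth hypersurface, and
$D\simeq T^c\wedge Q$ by Lemma \ref{susp}(b). By Theorem \ref{oka},
applied to $A=k[D]$, the homotopy class of our self-map contains a
morphism $\gamma:D\to D$. Then $\Sigma^\infty\gamma_+$ is an
isomorphism.

The equivalences just used induce an isomorphism
$$
\widetilde H_{i+2c+2r-1}(D)\cong H_i(Z)
$$
under which $\gamma_*$ corresponds to $u$. It is composed of maps
induced by morphisms, boundary maps and Thom isomorphisms, so it
respects mixed Hodge structures up to a Tate twist. The shift of
degrees is odd, whence
$\Delta_\lambda(\gamma_*)=\Delta_\lambda(u)^{-1}$.

Proposition \ref{cone} now yields a stably contractible variety
$X_\gamma$ of torsion $\Delta_\lambda(u)$. By Lemma \ref{ci} we may
regard it as a smooth complete intersection. Take
$Y=\Su^{c'}X_\gamma$ with $c'$ large, and apply Corollaries
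\ref{retract}(b) and \ref{tors}(b).
\end{proof}

\subsection{The computation}

Let $\zeta=e^{2\pi i/5}$, and let $C$ be the affine curve
$y^2=x^5+1$, with the automorphism $\alpha(x,y)=(\zeta x,y)$. In
the group ring of $\langle\alpha\rangle$ we have
$$
(\alpha+\alpha^{-1}-1)(\alpha^2+\alpha^{-2}-1)=1.
$$
Let $u=\alpha+\alpha^{-1}-1$. For an elliptic curve $E$ let
$E^\circ$ be its affine Weierstrass model, and let $\alpha$ act on
$C\times E^\circ$ through the first factor. Both $C$ and $E^\circ$
have a single point at infinity, so their first cohomology is that
of their compactifications.

\begin{lemma}\label{separ}
Let $E_0,\dots,E_l$ be pairwise non-isogenous complex elliptic
curves without complex multiplication. There is a Hodge operator
$h$ such that
$$
\Delta_{30}\bigl(u\,|\,H_*(C\times E_0^\circ)\bigr)=
\Bigl(\frac{3+\sqrt5}2\Bigr)^2
$$
and $H_*(C\times E_i^\circ)_\lambda=0$ for $\lambda=30^{\pm1}$ and
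$i\ge1$.
\end{lemma}

\begin{proof}
We have $H^1(C,\CC)=V_1\oplus\dots\oplus V_4$, where $V_j$ is the
line on which $\alpha^*$ acts by $\zeta^j$. The forms $dx/y$ and
$x\,dx/y$ show that $H^{1,0}=V_1\oplus V_2$. Choose
$\rho\in\Aut(\CC)$ with $\rho(\zeta)=\zeta^2$. Then
$\rho V_j=V_{2j}$, with indices modulo $5$. So
$h_2\cdot\rho h_3\rho^{-1}$ acts on $V_1$, $V_2$, $V_3$, $V_4$ by
$2/3$, $6$, $1/6$, $3/2$.

Let $H=H^1(C)\oplus\bigoplus_iH^1(E_i)$. The Hodge group of $H$ is
the smallest $\QQ$-subgroup of $\GL(H)$ whose complex points
contain all $h_w$. These complex points are exactly the
restrictions of Hodge operators: the latter are generated by
connected algebraic subgroups, so they form a closed subgroup, and
it is stable under $\Aut(\CC)$. The Hodge group of $H^1(C)$
preserves the lines $V_j$, so it is a torus. That of
$\bigoplus_iH^1(E_i)$ is $\SL_2^{l+1}$ by \cite{Im}. Hence the
derived group of the Hodge group of $H$ is $\SL_2^{l+1}$, acting
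trivially on $H^1(C)$.

Consequently there is a Hodge operator $h$ that acts on $H^1(C)$ as
above, has eigenvalues $5^{\pm1}$ on $H^1(E_0)$, and is trivial on
$H^1(E_i)$ for $i\ge1$. The eigenvalues $30^{\pm1}$ do not occur
for $C\times E_i^\circ$, $i\ge1$. For $C\times E_0^\circ$ each
occurs once, in $V_2\otimes H^1(E_0)$ and in $V_3\otimes H^1(E_0)$
respectively. On both lines $u$ acts by
$\zeta^2+\zeta^{-2}-1=-(3+\sqrt5)/2$. Passing to homology gives the
assertion.
\end{proof}

\begin{theorem}\label{main}\leavevmode\par
\begin{itemize}
\item[(a)] There are projective $\QQ$-algebras $A_1,A_2,\dots$ such
that, for every field $k$ of characteristic $0$, the classes of the
$A_i\otimes_\QQ k$ are linearly independent in $\tKnl(k)$. In
particular, no $A_i\otimes_\QQ k$ is stably polynomial.
\item[(b)] The group $\tKnl(\CC)$ has rank $2^{\aleph_0}$.
\end{itemize}
\end{theorem}

\begin{proof}
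(a) Let $K=\QQ(\zeta)$. Choose distinct primes $p_1,p_2,\dots$
congruent to $1$ modulo $5$; they split completely in $K$. Let
$E_i$ be an elliptic curve over $K$ whose $j$-invariant is
non-integral at exactly one prime of $K$, and let this prime lie
over $p_i$. The conjugates $E_i^\sigma$, for all $i$ and all
$\sigma:K\to\CC$, have non-integral $j$-invariants, so they have no
complex multiplication. They are pairwise non-isogenous over $\CC$,
since isogenous curves have integral $j$-invariants at the same
primes.

Let $Z_i$ be the $K$-variety $C\times_KE_i^\circ$, regarded as a
variety over $\QQ$. It is a smooth complete intersection in
$\AA^5_\QQ$, with $\zeta$ as the fifth coordinate, and $\alpha$
acts on it over $\QQ$. Its complexification is the disjoint union
of the four varieties $C\times(E_i^\sigma)^\circ$. Theorem
\ref{realize}, applied to $Z_i$ and $u$, gives a retract
$Y_i=\Spec A_i$ of an affine space over $\QQ$.

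Fix $i\le l$. Apply Lemma \ref{separ} to all conjugates of
$E_1,\dots,E_l$, with $E_i$ in the role of $E_0$. We obtain a Hodge
operator for which
$$
\tau_{30}(Y_i)=\Bigl(\frac{3+\sqrt5}2\Bigr)^2,\qquad
\tau_{30}(Y_j)=1\quad(j\le l,\ j\ne i).
$$
By Corollary \ref{tors}(a) the classes of $Y_1,\dots,Y_l$ are
linearly independent in $\tKnl(\CC)$.

A relation in $\tKnl(k)$ is an isomorphism between tensor products
of the $A_i\otimes k$, of polynomial rings, and of one further
projective algebra that occurs on both sides. All these data are
defined over a finitely generated subfield of $k$, and this
subfield embeds into $\CC$. So the relation is trivial.

(b) Isogeny classes of complex elliptic curves are countable, and
only countably many curves have complex multiplication. So there
are $2^{\aleph_0}$ pairwise non-isogenous curves $E$ without it. As
in (a), the retracts obtained from the varieties $C\times E^\circ$
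have linearly independent classes. On the other hand, there are
only $2^{\aleph_0}$ isomorphism classes of finitely generated
$\CC$-algebras.
\end{proof}

\begin{remark}
The varieties in Theorem \ref{main} are smooth, affine, rational
and $\AA^1$-contractible. The decompositions in Lemma \ref{susp}(a)
and Proposition \ref{cone} show that they also have the class of an
affine space in the Grothendieck ring of varieties. So none of
these invariants separates them from affine spaces. The torsion
does so because it records the isomorphism by which the homology of
the boundary strata cancels, as Whitehead torsion does for an
$h$-cobordism.
\end{remark}

\end{document}
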